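# Real forms of the Jiang–Su algebra and of UHF algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a strongly self-absorbing $C^*$-algebra has at most one real form. In particular, the Jiang–Su algebra $\mathcal Z$ and the CAR algebra each have exactly one involutory antiautomorphism up to conjugacy. We also determine the real forms of every UHF algebra, and we prove that absorption of a strongly self-absorbing algebra passes from a unital separable $C^*$-algebra to all its real forms. The main tool is a real version of the Rørdam–Winter criterion for embedding the dimension-drop algebra $Z_{n,n+1}$.

## 1 Introduction

A real form of a complex $C^*$-algebra $A$ is a real $C^*$-algebra with complexification $A$. Classifying real forms amounts to classifying the involutory $*$-antiautomorphisms of $A$ up to conjugacy. For the hyperfinite II$_1$ factor this was done in 1980, when Størmer [27] and Giordano and Jones [12] proved that there is only one real form. The $C^*$-algebraic counterparts of this factor are the UHF algebras and the strongly self-absorbing algebras of [28], and one would like to know their real forms too.

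In the purely infinite case, with the UCT, the answer comes from the real Kirchberg–Phillips theorem of Boersema, Ruiz and Stacey [4]. In the stably finite case the classification results assume that the real form is itself a limit of suitable building blocks. This is so in the work of Stacey [24], Goodearl and Handelman [13] and Giordano [11] on AF algebras, and in Stacey's construction of a real Jiang–Su algebra [25]. The assumption is a serious one: Blackadar [2] found a linear symmetry of the CAR algebra whose fixed point algebra is not AF. The closest result without this assumption that we know of is Stacey's theorem [26] that tracial rank zero passes to the real forms of a simple monotracial algebra. To our knowledge it has remained open whether the CAR algebra, or $\mathcal Z$, has a real form other than the obvious one.

We show that neither does. In fact every strongly self-absorbing $C^*$-algebra has at most one real form, and the UCT is not needed for this (Corollary 6.2). A UHF algebra has only the real forms built from real or quaternionic matrices, so it has either one or two (Theorem 7.3). Along the way we prove that every real form of a unital separable $\mathcal Z$-stable algebra absorbs the real Jiang–Su algebra, with no simplicity or nuclearity assumption (Theorem 6.1).

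Our starting point is an idea of Rørdam and Winter [22]. They showed that an order zero map from $M_n$, whose defect is Cuntz dominated by one of its own corners, can be traded for two commuting order zero maps from $M_n$ and $M_{n+1}$ that add up to the unit. In other words, it yields a unital image of $Z_{n,n+1}$. We carry this out over the reals and then use that $n$ and $n+1$ have opposite parity. A matrix algebra of even size contains a purely imaginary symmetry, which models the antipodal map of $S^0$. One of odd size contains no such element, but its spin matrices approximately model the antipodal map of $S^2$. The dimension-drop algebra forms the join of the two models, and $S^0*S^2=S^3$.

It follows that the central sequence algebra of a $\mathcal Z$-stable algebra contains a 3-sphere on which complex conjugation acts antipodally. This is a conjugate-linear version of finite Rokhlin dimension with commuting towers [15, 14, 10]. For linear actions of nontrivial finite groups on $\mathcal Z$ that property never holds [14]. With the sphere at hand, a real construction can be replaced by an equivariant family of complex constructions indexed by $S^3$. Such a family exists whenever the space of complex constructions is sufficiently connected.

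Section 2 collects the background. Section 3 treats real dimension-drop algebras, and Section 4 maps them into central sequence algebras. In Section 5 we prove a descent theorem for isomorphisms. It is applied to strongly self-absorbing algebras in Section 6 and to UHF algebras in Section 7.

## 2 Some background results

All $C^*$-algebras below are complex unless we say otherwise. A *real structure* on $A$ is a conjugate-linear $*$-automorphism $a\mapsto\bar a$ of order two. Its fixed points are called *real*, and they make up the associated real form. A linear map is *real* if it intertwines the real structures, and $A\cong_{\mathbb R}B$ means that there is a real isomorphism. A $*$-homomorphism is real as soon as it sends a generating set of real elements to real elements.

Each $s\in A$ can be written $s_1+is_2$ with $s_1,s_2$ real. If $b$ is real, then
$$\text{the real part of } s^*bs \text{ is } s_1^*bs_1+s_2^*bs_2. \tag{2.1}$$

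Tensor products carry the product real structure, and $C^{\otimes N}$ denotes the maximal tensor power. Matrix algebras, and the dimension-drop algebras
$$Z_{p,q}=\{f\in C([0,1],M_p\otimes M_q)\mid f(0)\in M_p\otimes 1,\ f(1)\in 1\otimes M_q\},$$
carry entrywise conjugation. The flip of $\mathbb R^n\otimes\mathbb R^n$ has determinant $(-1)^{n(n-1)/2}$, so it lies in $SO(n^2)$ when $4\mid n$.

The algebra $C(S^3)$ will always have the *antipodal* real structure $\bar f(y)=\overline{f(-y)}$. Thus the real elements of $C(S^3)\otimes A$ are the continuous functions $f\colon S^3\to A$ with $f(-y)=\overline{f(y)}$.

Order zero maps are understood to be completely positive and contractive. Such a map $\varphi\colon M_n\to A$ has the form $\varphi(x)=\tilde\varphi(\iota\otimes x)$, where $\tilde\varphi$ is a $*$-homomorphism on $C_0((0,1])\otimes M_n$ and $\iota(t)=t$; see [22, Proposition 2.3]. In particular $\varphi(x)\varphi(y)=\varphi(1)\varphi(xy)$. For a positive contraction $f\in C_0((0,1])$ we put $f(\varphi)(x)=\tilde\varphi(f\otimes x)$. This is again an order zero map, and it is real if $\varphi$ is.

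We write $\langle a\rangle$ for the Cuntz class of a positive element $a$. For unital $A$ we put $A_\infty=\ell^\infty(A)/c_0(A)$ and $F(A)=A_\infty\cap A'$. Both inherit any real structure on $A$. We shall use the following known results.

**Proposition 2.1.**

1. (Toms–Winter [28].) If $A$ is unital, separable and $\mathcal Z$-stable, then $\mathcal Z$ embeds unitally into $F(A)$.
2. (Rørdam [21].) In the Cuntz semigroup of a $\mathcal Z$-stable algebra, $(k+1)x\le ky$ implies $x\le y$.
3. (Winter [29], Dadarlat–Winter [8].) A strongly self-absorbing algebra $\mathcal D$ is $\mathcal Z$-stable. There are an isomorphism $\theta\colon\mathcal D\to\mathcal D\otimes\mathcal D$ and a norm continuous path of unitaries $(u_t)_{t\ge0}$ such that $u_t(d\otimes1)u_t^*\to\theta(d)$ for all $d\in\mathcal D$.
4. (Jiang–Su [17].) Unital simple infinite dimensional AF algebras are $\mathcal Z$-stable.

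The algebra $\mathcal Z$ has at least one real structure. Besides [25], this follows from its description as the $C^*$-algebra of an étale equivalence relation [9], where one can conjugate functions pointwise.

**Lemma 2.2.** *Let $A$ be unital and separable with a real structure, and let $C,C'\subseteq F(A)$ be separable. There is a unital real endomorphism $\gamma$ of $F(A)$ such that $\gamma(C)$ commutes with $C'$.*

**Proof.** Let $(c_{i,n})_n$ and $(c'_{j,n})_n$ represent dense sequences in $C$ and $C'$. Choose $k(1)<k(2)<\cdots$ with $\|[c_{i,k(n)},c'_{j,n}]\|<1/n$ for $i,j\le n$. Let $\gamma$ be induced by $(x_n)\mapsto(x_{k(n)})$. ∎

**Remark 2.3.** Let $X$ be a space with a continuous involution, and give spheres the antipodal involution. An equivariant map $S^k\to X$ which is null-homotopic as a plain map extends to an equivariant map $S^{k+1}\to X$. Indeed, use the null-homotopy on the upper hemisphere, and let equivariance define the map on the lower one. So there is an equivariant map $S^3\to X$ whenever $X$ is non-empty and 2-connected.

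## 3 Real dimension-drop algebras and the 3-sphere

We begin with a real version of the implication (iii) ⇒ (iv) in [22, Proposition 5.1]. Over the reals one has to keep track of a determinant, so we give a full proof. It identifies the universal algebra for the relations, as Sato did in the complex case [23].

**Proposition 3.1.** *Let $B$ be a unital $C^*$-algebra with a real structure, and let $4\mid n$. Suppose that $\psi\colon M_n\to B$ is a real order zero map and $v\in B$ is a real element with*
$$v^*v=1-\psi(1),\qquad \psi(e_{11})v=v. \tag{3.1}$$
*Then there is a unital real $*$-homomorphism $Z_{n,n+1}\to B$.*

**Proof.** Let $U$ be the universal unital $C^*$-algebra generated by an order zero map $\psi$ and an element $v$ satisfying (3.1). Put $h=\psi(1)$ and $w_i=\psi(e_{i1})v$, so that $w_1=v$. We have $hv=\psi(e_{11})^2v=v$, and therefore
$$hw_i=w_i,\qquad \psi(e_{kl})w_i=\delta_{li}w_k,\qquad w_i^*w_j=\delta_{ij}(1-h),\qquad vw_i=0. \tag{3.2}$$
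The last identity holds because $v^*vw_i=(1-h)w_i=0$. Put
$$z=(1-h)+\sum_{i=1}^n w_iw_i^*.$$
This is a sum of mutually orthogonal positive contractions. By (3.2), $zv=v(1-h)=vz$. Also, multiplying $\sum_i w_iw_i^*$ by $\psi(e_{kl})$ on either side gives $w_kw_l^*$. Hence $z$ is central.

Index the matrix units of $M_{n+1}$ by $0,\dots,n$, and regard $M_n$ as the corner indexed by $1,\dots,n$. Put $\lambda(x)=e_{00}\otimes x+x\otimes1$ for $x\in M_n$, and
$$E=\{f\in C([0,1],M_{n+1}\otimes M_n)\mid f(0)\in\lambda(M_n),\ f(1)\in M_{n+1}\otimes1\}.$$
The formulas
$$\psi(x)(t)=(1-t)e_{00}\otimes x+x\otimes1,\qquad v(t)=t^{1/2}e_{10}\otimes1 \tag{3.3}$$
define a $*$-homomorphism $\pi\colon U\to E$ with $\pi(z)(t)=t1$. The image of $\pi$ thus contains $C([0,1])$. It also exhausts each fibre of $E$, so $\pi$ is onto.

To see that $\pi$ is injective, consider an irreducible representation of $U$ on a Hilbert space $H$. Here $z$ acts as a scalar $t\in[0,1]$. If $t=0$, then $v=0$ and $\psi$ is a unital representation of $M_n$. If $t>0$, then $1-h=tP$ for a projection $P$, and the operators $t^{-1/2}w_i$ are matrix units $e_{i0}$ for a decomposition $H=\mathbb C^{n+1}\otimes PH$. By (3.2), $\psi(x)$ acts as $x\otimes1$ on $(1-P)H$. On $PH$ the map $\psi$ is zero if $t=1$, and is $1-t$ times a unital representation if $t<1$. In each case the representation factors through (3.3) at the point $t$. So $\pi$ is an isomorphism.

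The generators (3.3) are real. Hence the given $\psi$ and $v$ induce a unital real $*$-homomorphism $E\to B$. Finally, the orthogonal matrix
$$W=e_{00}\otimes1+\sum_{i,j\ge1}e_{ij}\otimes e_{ji}$$
has determinant one and satisfies $W\lambda(x)W^*=1\otimes x$. Conjugating by a path of orthogonal matrices from $W$ to $1$, and then exchanging the tensor factors, gives $E\cong_{\mathbb R}Z_{n,n+1}$. ∎

The next lemma uses the spin matrices, a standard source of almost commuting matrices (see [6]). What matters here is that they are purely imaginary in odd dimensions.

**Lemma 3.2.** *For even $n$ there are self-adjoint elements $x_0,x_1,x_2,x_3\in Z_{n,n+1}$ with*
$$\bar x_k=-x_k,\qquad \sum_{k=0}^3x_k^2=1,\qquad \|[x_k,x_l]\|\le 2/n.$$

**Proof.** Let $J\in M_n$ be the direct sum of $n/2$ copies of $\left(\begin{smallmatrix}0&-i\\ i&0\end{smallmatrix}\right)$. Put $j=n/2$. The irreducible representation of $SO(3)$ of dimension $2j+1$ is defined over $\mathbb R$. So there are self-adjoint $L_1,L_2,L_3\in M_{n+1}$ with $\bar L_k=-L_k$, $\|L_k\|=j$, $\sum_k L_k^2=j(j+1)$, and $[L_1,L_2]=iL_3$ together with its cyclic permutations. Take
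$$x_0(t)=(1-t)^{1/2}J\otimes1,\qquad x_k(t)=\Big(\frac{t}{j(j+1)}\Big)^{1/2}1\otimes L_k\quad(k=1,2,3).\qquad ∎$$

## 4 An embedding theorem for the central sequence algebra

In this section we find solutions of (3.1) in $F(A)$, for an arbitrary real structure on a $\mathcal Z$-stable algebra $A$. The difficulty is that a copy of $\mathcal Z$ in $F(A)$ need not be related in any way to its complex conjugate. We overcome this by passing to tensor powers.

Divisibility in tensor powers was studied by Kirchberg and Rørdam [19], whose character problem was recently solved in [30]. That solution implies a complex form of the following lemma, and the arguments may overlap. We do not use it.

**Lemma 4.1.** *Let $C$ be a unital $C^*$-algebra with a real structure. Suppose that $C$ contains two orthogonal full positive elements, not necessarily real. Then some tensor power of $C$ contains a real element $x$ such that $x^2=0$ and $x^*x$ is full.*

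**Proof.** Let $a_0,b_0$ be the given elements. In $C^{\otimes2}$, the elements
$$a=a_0\otimes a_0+\bar a_0\otimes\bar a_0,\qquad b=b_0\otimes\bar b_0+\bar b_0\otimes b_0$$
are real, positive and full. They are orthogonal, since each of the four products vanishes in one of the two factors. Replace $C$ by $C^{\otimes 2}$. By fullness and (2.1), there are real $y_1,\dots,y_m$ such that the elements $c_i=y_i^*by_i$ add up to $1$.

Choose $N\ge 2$ with $m^N(1-m^{-2})^{N(N-1)/2}<1$. We claim that the pairs $k<l$ in $\{1,\dots,N\}$ can be given labels $(i_{kl},j_{kl})\in\{1,\dots,m\}^2$ with the following property:

> for every $\gamma\colon\{1,\dots,N\}\to\{1,\dots,m\}$ there is a pair $k<l$ with $(\gamma(k),\gamma(l))=(i_{kl},j_{kl})$.

Indeed, if the labels are chosen independently and uniformly, this fails for a fixed $\gamma$ with probability $(1-m^{-2})^{N(N-1)/2}$, and there are $m^N$ functions $\gamma$.

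Write $c^{(k)}$ for the copy of $c$ in the $k$th factor of $C^{\otimes N}$, and put $T=\sum_{k<l}c_{i_{kl}}^{(k)}c_{j_{kl}}^{(l)}$. Each term in the expansion
$$1=\sum_\gamma\ \prod_{k=1}^N c^{(k)}_{\gamma(k)}$$
is a product of commuting positive contractions, and by the claim it is dominated by $T$. Hence $T\ge m^{-N}$.

Let $x_{kl}$ be the elementary tensor with $b^{1/2}y_{i_{kl}}a^{1/2}$ in the $k$th factor, $b^{1/2}y_{j_{kl}}a^{1/2}$ in the $l$th factor, and $a^{1/2}$ elsewhere. Since $ab=0$, we have $x_{kl}x_{k'l'}=0$ always, and $x_{kl}^*x_{k'l'}=0$ for distinct pairs. Thus $x=\sum_{k<l}x_{kl}$ is real, $x^2=0$, and
$$x^*x=(a^{1/2})^{\otimes N}\,T\,(a^{1/2})^{\otimes N}\ge m^{-N}a^{\otimes N}.$$
The right-hand side is full. ∎

We also need to combine commuting order zero maps. The complex version of this device is used in [18].

**Lemma 4.2.** *Let $4\mid d$, and let $\varphi_1,\varphi_2\colon M_d\to C$ be real order zero maps with commuting ranges, where $C$ is unital. There is a real order zero map $\Phi\colon M_d\to C$ with*
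$$1-\Phi(1)=(1-\varphi_1(1))(1-\varphi_2(1)).$$

**Proof.** Let $G=\{f\in C([0,1],M_d)\mid f(0)\in\mathbb C1\}$ be the unitized cone. The two maps induce a unital real $*$-homomorphism $G\otimes G\to C$, so it suffices to construct $\Phi$ in $G\otimes G$. This algebra consists of the continuous functions $g\colon[0,1]^2\to M_d\otimes M_d$ with $g(s,0)\in M_d\otimes1$ and $g(0,t)\in1\otimes M_d$. Take a path $o\colon[0,1]\to SO(d^2)$ from $1$ to the flip, and put
$$\Phi(x)(s,t)=(s+t-st)\;o\Big(\frac t{s+t}\Big)(x\otimes1)\,o\Big(\frac t{s+t}\Big)^*,$$
with value $0$ at the origin. ∎

**Proposition 4.3.** *Let $A$ be a unital separable $\mathcal Z$-stable $C^*$-algebra with a real structure, and let $n\ge4$ be a power of $2$. There is a unital real $*$-homomorphism $Z_{n,n+1}\to F(A)$.*

**Proof.** Call a unital separable algebra with a real structure *admissible* if it has a unital real $*$-homomorphism into $F(A)$. By Lemma 2.2, tensor powers of admissible algebras are admissible.

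A unital copy of $\mathcal Z$ in $F(A)$ and its conjugate generate an admissible algebra with two orthogonal full positive elements. By Lemma 4.1, some admissible algebra contains a real contraction $x$ with $x^2=0$ and $x^*x$ full. It defines a real order zero map on $M_2$ by
$$e_{11}\mapsto xx^*,\qquad e_{22}\mapsto x^*x,\qquad e_{12}\mapsto|x^*|x,$$
see [22, Proposition 2.4]. Put $d=2n$. Taking tensor powers of this map, we get an admissible $C$ and a real order zero map $\varphi_0\colon M_d\to C$ with $\varphi_0(e_{11})$ full.

Choose $0<\delta<1$ such that $e=(\varphi_0(e_{11})-\delta)_+$ is still full, and then $m$ such that $\langle1\rangle\le m\langle e\rangle$. Put $\varphi=f_\delta(\varphi_0)$, where $f_\delta(t)=\min\{1,t/\delta\}$, and put $r=1-\varphi(1)$. Then $re=0$.

Let $N=md+1$. Repeated use of Lemma 4.2 gives a real order zero map $\Phi\colon M_d\to C^{\otimes N}$ with $1-\Phi(1)=r^{\otimes N}$. Let $e_k$ be obtained from $r^{\otimes N}$ by replacing the $k$th factor with $e$. Then $\langle r^{\otimes N}\rangle\le m\langle e_k\rangle$ for each $k$. The $e_k$ are orthogonal to each other and to $r^{\otimes N}$, so $\Phi(1)$ acts as a unit on their sum. With $y=(\Phi(e_{11})-\frac12)_+$, we obtain
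$$(md+1)\langle r^{\otimes N}\rangle\le m\Big\langle\sum_ke_k\Big\rangle\le m\big\langle(\Phi(1)-\tfrac12)_+\big\rangle=md\,\langle y\rangle .$$
Proposition 2.1(2) now gives $r^{\otimes N}\precsim y$ in $C^{\otimes N}\otimes\mathcal Z$.

Fix a unital real $*$-homomorphism $C^{\otimes N}\to F(A)$, and keep the same notation for images. By Lemma 2.2 this map extends to a $*$-homomorphism on $C^{\otimes N}\otimes\mathcal Z$, which need not be real. So $r^{\otimes N}\precsim y$ in $F(A)$, and $(r^{\otimes N}-\frac12)_+=s^*ys$ for some $s\in F(A)$. Taking real parts, we find real $s_1,s_2$ with
$$(r^{\otimes N}-\tfrac12)_+=s_1^*ys_1+s_2^*ys_2 .$$

Let $g(t)=(t-\frac12)_+^{1/2}$, and let $\kappa\colon M_n\to M_{2n}$ be a unital real embedding with $\kappa(e_{11})=e_{11}+e_{22}$. Define
$$v=\sqrt2\,\big(g(\Phi)(e_{11})s_1+g(\Phi)(e_{21})s_2\big),\qquad \psi=f_{1/2}(\Phi)\circ\kappa .$$
Both are real. We have $\psi(e_{11})v=v$, because $f_{1/2}g=g$. Moreover,
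$$v^*v=2(r^{\otimes N}-\tfrac12)_+=(1-2\Phi(1))_+=1-\psi(1).$$
So Proposition 3.1 applies. ∎

**Theorem 4.4.** *Let $A$ be a unital separable $\mathcal Z$-stable $C^*$-algebra with a real structure. There is a unital real $*$-homomorphism $C(S^3)\to F(A)$.*

**Proof.** Combine Proposition 4.3 with Lemma 3.2. For each $n=2^j\ge 4$, represent the resulting four elements of $F(A)$ by sequences of self-adjoint, purely imaginary contractions in $A$. Choose one term far out in these sequences for each $j$. This produces commuting self-adjoint elements $x_0,\dots,x_3\in F(A)$ with $\bar x_k=-x_k$ and $\sum_k x_k^2=1$. Send the coordinate functions of $S^3$ to them. ∎

## 5 A descent theorem for isomorphisms

Let $A\subseteq B$ be a unital inclusion of separable $C^*$-algebras. Let $X(A,B)$ be the set of norm continuous paths of unitaries $(u_t)_{t\ge0}$ in $B$ such that $u_0=1$ and $\operatorname{Ad}u_t|_A$ converges pointwise to an isomorphism from $A$ onto $B$. We give it the topology defined by the pseudometrics
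$$\sup_{t\le T}\|u_t-u'_t\|\quad(T>0),\qquad\qquad \sup_{t\ge0}\|u_tau_t^*-u'_tau_t'^{\,*}\|\quad(a\in A).$$

This space is non-empty exactly when the inclusion is asymptotically unitarily equivalent to an isomorphism, since a path $(u_t)$ can be replaced by $(u_0^*u_t)$. The following observation is in the spirit of the proof by Dadarlat and Pennig [7] that $\operatorname{Aut}(\mathcal D)$ is contractible.

**Lemma 5.1.** *If $X(A,B)$ is non-empty, then it is contractible.*

**Proof.** Fix $v\in X(A,B)$, with limit $\theta$. For $u\in X(A,B)$ and $s\in[0,\infty]$, put
$$u^s_t=u_t\quad(t\le s),\qquad u^s_t=u_sv_s^*v_t\quad(t\ge s).$$
For finite $s$, the maps $\operatorname{Ad}u^s_t|_A$ converge to the isomorphism $\operatorname{Ad}(u_sv_s^*)\circ\theta$. So $u^s\in X(A,B)$, with $u^0=v$ and $u^\infty=u$.

The map $(u,s)\mapsto u^s$ is continuous at points with $s$ finite, by uniform continuity on bounded intervals. It is also continuous at points with $s=\infty$. Indeed, for $t\ge s$ and $a\in A$,
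$$\|\operatorname{Ad}u^s_t(a)-\operatorname{Ad}u_s(a)\|=\|v_tav_t^*-v_sav_s^*\|,$$
and this tends to zero as $s\to\infty$, uniformly in $u$ and $t$. ∎

**Theorem 5.2.** *Let $A\subseteq B$ be a unital real inclusion of separable $C^*$-algebras with real structures. Suppose that*

1. *the inclusion is asymptotically unitarily equivalent to an isomorphism, where neither the unitaries nor the isomorphism need be real;*
2. *there is a unital real $*$-homomorphism $\sigma\colon C(S^3)\to A_\infty\cap B'\subseteq B_\infty$.*

*Then the inclusion is approximately unitarily equivalent, through real unitaries, to a real isomorphism $A\to B$.*

**Proof.** Complex conjugation is a continuous involution of $X(A,B)$. By Lemma 5.1 and Remark 2.3, there is an equivariant map $y\mapsto u^y$ from $S^3$ to $X(A,B)$. The formula $U_t(y)=u^y_t$ defines real unitaries $U_t\in C(S^3,B)$.

By compactness of $S^3$, the limit $\Theta(f)=\lim_tU_tfU_t^*$ exists in norm for every $f\in C(S^3,A)$. The $*$-homomorphism $\Theta\colon C(S^3,A)\to C(S^3,B)$ is $C(S^3)$-linear and an isomorphism in each fibre. Hence it is an isomorphism.

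Let finite sets $\mathcal G\subseteq A$ and $\mathcal F\subseteq B$, and $\varepsilon>0$, be given. Choose $s$ such that $\|U_taU_t^*-\Theta(a)\|<\varepsilon/2$ for all $a\in\mathcal G$ and $t\ge s$. For $b\in\mathcal F$ put $f_b=\Theta^{-1}(U_sbU_s^*)$. Choose $t\ge s$ such that $\|U_tf_bU_t^*-\Theta(f_b)\|<\varepsilon$ for all $b\in\mathcal F$. The real unitary $W=U_s^*U_t$ then satisfies
$$\|[W,a]\|<\varepsilon\quad(a\in\mathcal G),\qquad \|W^*bW-f_b\|<\varepsilon\quad(b\in\mathcal F).$$

By (2), the formula $\Lambda(f\otimes b)=\sigma(f)b$ defines a unital real $*$-homomorphism $\Lambda\colon C(S^3)\otimes B\to B_\infty$. It fixes $B$ and maps $C(S^3)\otimes A$ into $A_\infty$. Using polar decomposition, represent $\Lambda(W)$ by a sequence of real unitaries. A sufficiently late term $w\in B$ satisfies
$$\|[w,a]\|<\varepsilon\quad(a\in\mathcal G),\qquad \operatorname{dist}(w^*bw,A)<\varepsilon\quad(b\in\mathcal F). \tag{5.1}$$

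We finish with the usual one-sided intertwining [20, Proposition 2.3.5]. Take dense sequences $(a_j)$ in $A$ and $(b_j)$ in $B$. By (5.1) we can inductively choose real unitaries $w_n\in B$ and elements $a_{j,n}\in A$, for $j\le n$, such that
$$\|w_n^*\cdots w_1^*b_jw_1\cdots w_n-a_{j,n}\|<2^{-n},$$
and such that $w_n$ commutes to within $2^{-n}$ with $a_1,\dots,a_n$ and with all $a_{j,m}$ for $m<n$. Then $\operatorname{Ad}(w_1\cdots w_n)|_A$ converges pointwise to a real isometric $*$-homomorphism $\theta$. Since $\|\theta(a_{j,n})-b_j\|\le2^{1-n}$, it is onto. ∎

## 6 Real forms of strongly self-absorbing $C^*$-algebras

We can now prove the first of our main results. No compatibility between the two real structures in it is assumed.

**Theorem 6.1.** *Let $\mathcal D$ be strongly self-absorbing, and let $A$ be a unital separable $C^*$-algebra with $A\cong A\otimes\mathcal D$. For any real structures on $A$ and on $\mathcal D$,*
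$$A\cong_{\mathbb R}A\otimes\mathcal D.$$
*The isomorphism can be chosen approximately unitarily equivalent to $a\mapsto a\otimes1$ through real unitaries.*

**Proof.** Apply Theorem 5.2 to $A\otimes1\subseteq A\otimes\mathcal D$. Condition (1) concerns only the complex algebras. It follows from Proposition 2.1(3) after writing $A\cong A_0\otimes\mathcal D$. The algebra $A$ is $\mathcal Z$-stable, so Theorem 4.4 gives a unital real $*$-homomorphism $C(S^3)\to F(A)$. Its image commutes with $A\otimes\mathcal D$, which is condition (2). ∎

**Corollary 6.2.** *A strongly self-absorbing $C^*$-algebra has at most one real form up to isomorphism. In particular, $\mathcal Z$ and the CAR algebra each have exactly one involutory $*$-antiautomorphism up to conjugacy.*

**Proof.** Let $\mathcal D_1$ and $\mathcal D_2$ denote $\mathcal D$ equipped with two real structures. Theorem 6.1 gives
$$\mathcal D_1\cong_{\mathbb R}\mathcal D_1\otimes\mathcal D_2\cong_{\mathbb R}\mathcal D_2.\qquad ∎$$

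From now on $\mathcal Z$ carries its real structure. We can use it to remove condition (2) from Theorem 5.2.

**Corollary 6.3.** *Let $A$ and $B$ be unital separable $\mathcal Z$-stable $C^*$-algebras with real structures. If some unital real embedding $A\to B$ is asymptotically unitarily equivalent to a complex isomorphism, then $A\cong_{\mathbb R}B$.*

**Proof.** The inclusion $A\otimes\mathcal Z\subseteq B\otimes\mathcal Z$ satisfies (1) of Theorem 5.2. It satisfies (2) by Theorem 4.4 applied to $\mathcal Z$. Hence $A\otimes\mathcal Z\cong_{\mathbb R}B\otimes\mathcal Z$, and Theorem 6.1 removes the factors $\mathcal Z$. ∎

For algebras that absorb the CAR algebra, Theorem 6.1 shows that every real structure has the Rokhlin property. Izumi's uniqueness argument for Rokhlin actions [16] then adapts as follows.

**Proposition 6.4.** *Let $A$ be unital and separable with $A\cong A\otimes M_{2^\infty}$. Two real structures $\alpha_0,\alpha_1$ on $A$ are conjugate if the linear automorphism $\alpha_0\alpha_1$ is approximately inner.*

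**Proof.** Let $\alpha,\beta$ be real structures with $\alpha\beta$ approximately inner. Let $\mathcal F\subseteq A$ be finite, and let $\varepsilon>0$. By Theorem 6.1, $(A,\beta)$ absorbs $M_{2^\infty}$ with entrywise conjugation. The imaginary symmetries in the factors $M_2$ therefore give a projection $p\in F(A)$ with $\beta(p)=1-p$.

Choose a unitary $u\in A$ such that $\operatorname{Ad}u$ is within $\varepsilon$ of $\alpha\beta$ on $\mathcal F\cup\beta(\mathcal F)\cup\beta\alpha(\mathcal F)$. Put $w=up+(1-p)$ and $\beta'=\operatorname{Ad}w\circ\beta\circ\operatorname{Ad}w^*$. Then
$$\beta'(a)=u\beta(a)u^*p+\beta(u^*au)(1-p),$$
so for $a\in\mathcal F$ we have
$$\|\beta'(a)-\alpha(a)\|<\varepsilon,\qquad \|[w,a]\|<\varepsilon+\|\beta(a)-\alpha(a)\|. \tag{6.1}$$
Passing to a representing sequence, we can arrange (6.1) with a unitary $w\in A$.

Fix a dense sequence $(x_j)$ in $A$. For $n=0,1,\dots$, apply (6.1) with $\beta=\alpha_n$, $\alpha=\alpha_{n+1}$, $\varepsilon=2^{-n}$ and a finite set $\mathcal F_n$. Call the resulting unitary $w_n$ and the resulting real structure $\alpha_{n+2}$, and put $W_n=w_nw_{n-2}w_{n-4}\cdots$. Choose the sets $\mathcal F_n$ increasing, with $\mathcal F_n$ containing $x_j$ and $W_{n-1}x_jW_{n-1}^*$ for $j\le n$ (where $W_{-1}=1$).

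By (6.1), $\|[w_n,a]\|<3\cdot2^{-n}$ for $a\in\mathcal F_{n-1}$. So $\operatorname{Ad}W_n$ and its inverse converge pointwise along the even integers, and also along the odd integers. Let $\mu_0$ and $\mu_1$ be the two limit automorphisms. Since $\alpha_{n+2}-\alpha_{n+1}\to0$ pointwise, we get $\mu_0\alpha_0\mu_0^{-1}=\mu_1\alpha_1\mu_1^{-1}$. ∎

If $A$ is also simple and nuclear and satisfies the UCT, then an automorphism is approximately inner exactly when it acts trivially on the total invariant of [5]. For such $A$, the hypothesis of Proposition 6.4 can therefore be read off from that invariant.

## 7 Real forms of UHF algebras

Throughout this section $A$ is a unital simple infinite dimensional AF algebra with a real structure. We write $A$ as the closure of an increasing union of unital finite dimensional subalgebras $A_m$, which are not assumed invariant under conjugation.

Choose matrix units in each $A_m$ that are sums of matrix units of $A_{m+1}$. The real structure fixing all of them will be called *standard*. To compare it with the given one, we first compare real projections.

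**Lemma 7.1.** *Suppose that conjugation acts trivially on $K_0(A)$. Let $p,q$ be real projections in a matrix algebra over $A$ with $[p]\le[q]$ in $K_0(A)$. Then there is a real element $v$ with $v^*v=p$ and $vv^*\le q$. If $[p]=[q]$, then $vv^*=q$.*

**Proof.** We may assume that $p,q\in A$ and $p\neq0$. Conjugation preserves the space
$$V=\{v\in A\mid v^*v=p,\ qv=v\}.$$
We claim that there is an equivariant map $S^3\to V$.

To compute the homotopy groups of $V$, we may move $p$ and $q$ into some $A_m$ by unitaries. The homotopy groups are then the direct limits of those of the spaces $V\cap A_m$, which are products of complex Stiefel manifolds.

Suppose that $[p]<[q]$. As $A$ is simple and infinite dimensional, the difference of the ranks of $q$ and $p$ tends to infinity, uniformly over the summands of $A_m$. So $V$ is weakly contractible, and Remark 2.3 gives the claim.

Suppose that $[p]=[q]$, and fix $v_0\in V$. Then $V=v_0U(pAp)$ is connected, $\pi_2(V)=0$, and $\pi_1(V)=H_1(V)=K_0(A)$. The class of a projection $e\le p$ corresponds to the loop $v_0(e^{i\vartheta}e+p-e)$. The conjugate loop is $\bar v_0(e^{-i\vartheta}\bar e+p-\bar e)$, so conjugation acts as $-1$ on $H_1(V)$.

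Take any equivariant map $S^1\to V$. Its class $x$ is fixed by conjugation, because the antipodal map of $S^1$ is homotopic to the identity. Thus $x=-x$, and so $x=0$, since $K_0(A)$ is torsion free. Two applications of Remark 2.3 now prove the claim.

The equivariant map is a real element of $C(S^3)\otimes A$. Theorem 4.4 provides a real $*$-homomorphism $C(S^3)\otimes A\to A_\infty$ that fixes $A$. We thus obtain a sequence of real elements $v_n\in qAp$ with $v_n^*v_n\to p$. For large $n$, the partial isometry in the polar decomposition of $v_n$ is a real element of $V$. The last assertion holds because non-zero projections in $A$ have non-zero class. ∎

**Theorem 7.2.** *The given real structure on $A$ is conjugate to the standard one if and only if $K_0(A)$ is generated by the classes of real projections in matrix algebras over $A$.*

**Proof.** The condition is clearly necessary, so assume that it holds. Then conjugation acts trivially on $K_0(A)$, and Lemma 7.1 is available.

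Any $x\ge0$ in $K_0(A)$ equals $[q]-[p]$ for some real projections $p,q$. Moving $p$ under $q$ and taking the complement, we see that $x$ is the class of a real projection. By Lemma 7.1 again, this projection can be placed under any given real projection whose class dominates $x$.

Give $A_m$ the standard real structure. The previous paragraph and Lemma 7.1 yield a unital real embedding $\eta_m\colon A_m\to A$ that agrees with the inclusion on $K_0$. Any two such embeddings $\eta,\eta'$ are conjugate by a real unitary. Indeed, for each summand of $A_m$ choose a real partial isometry $v$ from $\eta'(e_{11})$ to $\eta(e_{11})$, and add up all the elements $\eta(e_{i1})v\eta'(e_{1i})$.

We may therefore arrange that $\eta_{m+1}$ extends $\eta_m$. The limit $\eta\colon A\to A$ is a unital embedding that intertwines the standard real structure with the given one, and $K_0(\eta)=\mathrm{id}$.

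Choose complex unitaries $u_m$ with $\operatorname{Ad}u_m\circ\eta=\mathrm{id}$ on $A_m$. Then $u_{m+1}u_m^*$ lies in the AF algebra $A\cap A_m'$, whose unitary group is connected. Joining the $u_m$ by the corresponding paths shows that $\eta$ is asymptotically unitarily equivalent to the identity. Now apply Corollary 6.3. ∎

For UHF algebras the condition of Theorem 7.2 can be analysed with real $K$-theory. We recall the facts needed; see [3]. For a real $C^*$-algebra $S$ with complexification $A$, there is an exact sequence
$$\cdots\to KO_{n}(S)\xrightarrow{\ \eta\ }KO_{n+1}(S)\xrightarrow{\ c\ }K_{n+1}(A)\xrightarrow{\ r\beta^{-1}\ }KO_{n-1}(S)\to\cdots. \tag{7.1}$$
Here $c$ is complexification, $r$ is realification, $\beta$ is the Bott map, and $\eta$ now denotes multiplication by the generator of $KO_1(\mathbb R)$. If $\psi$ denotes conjugation, then
$$cr=1+\psi,\qquad \psi\beta=-\beta\psi,\qquad r\beta c=\eta^2.$$
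Moreover $KO_{-4}(S)\cong KO_0(S\otimes\mathbb H)$, and up to sign this isomorphism identifies $\beta^2c$ with complexification into $K_0(M_2(A))=K_0(A)$.

For a supernatural number $\mathfrak n$, let $M_{\mathfrak n}(\mathbb R)$ denote the corresponding inductive limit of real matrix algebras.

**Theorem 7.3.** *Let $\mathfrak n$ be an infinite supernatural number.*

1. *If $\mathfrak n$ is odd or divisible by $2^\infty$, then every real form of $M_{\mathfrak n}$ is isomorphic to $M_{\mathfrak n}(\mathbb R)$.*
2. *Otherwise $M_{\mathfrak n}$ has exactly two real forms, namely $M_{\mathfrak n}(\mathbb R)$ and $M_{\mathfrak n/2}(\mathbb R)\otimes\mathbb H$.*

**Proof.** Let $S$ be a real form of $A=M_{\mathfrak n}$. The trace identifies $K_0(A)$ with a subgroup $H\subseteq\mathbb Q$ containing $1$. Since the trace is unique, $\psi$ is the identity on $H$. Put
$$H_0=c\,KO_0(S),\qquad H_1=\beta^2c\,KO_{-4}(S).$$
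Both subgroups contain $2H$, by the relation $cr=1+\psi$ for $S$ and for $S\otimes\mathbb H$.

We claim that $H=H_0+H_1$. Let $x\in H$ and put $y=r\beta^{-1}x$. Then $cy=\beta^{-1}(x-\psi x)=0$. By (7.1), $y=\eta y'$ for some $y'\in KO_{-3}(S)$. Since $K_{-3}(A)=0$, also $y'=\eta z$ for some $z\in KO_{-4}(S)$. Therefore
$$r\beta^{-1}(x-\beta^2cz)=y-\eta^2z=0,$$
and (7.1) gives $x-\beta^2cz\in H_0$. This proves the claim.

The group $H/2H$ has order at most two, so $H_0=H$ or $H_1=H$. If $H_0=H$, then $S\cong M_{\mathfrak n}(\mathbb R)$ by Theorem 7.2. This case occurs when $2^\infty\mid\mathfrak n$, for then $2H=H$. It also occurs when $\mathfrak n$ is odd, for then $1\in H_0\setminus2H$. This proves (1).

Now let $\mathfrak n$ be even, and suppose that $H_1=H$. Theorem 7.2 gives $S\otimes\mathbb H\cong M_{2\mathfrak n}(\mathbb R)$. As $\mathbb H\otimes\mathbb H\cong M_4(\mathbb R)$, it follows that
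$$M_4(S)\cong M_4\big(M_{\mathfrak n/2}(\mathbb R)\otimes\mathbb H\big).$$
Thus $S$ and $M_{\mathfrak n/2}(\mathbb R)\otimes\mathbb H$ are corners of one real form of a UHF algebra, cut down by real projections of trace $1/4$. They are isomorphic by Lemma 7.1.

Finally, let $2^k$, with $1\le k<\infty$, be the largest power of $2$ dividing $\mathfrak n$. Then $M_{\mathfrak n}(\mathbb R)$ contains a projection of trace $2^{-k}$. Every projection in $M_{\mathfrak n/2}(\mathbb R)\otimes\mathbb H$ has trace in $\frac1l\mathbb Z$ for some integer $l$ dividing $\mathfrak n/2$. So the two real forms in (2) are not isomorphic. ∎

**Remarks 7.4.** The existence of an antipodal 3-sphere has a familiar shadow in $K$-theory. Atiyah [1] showed that, for antipodal spheres of dimension at least two, the Real $K$-theory of a space is a direct summand of that of its product with the sphere. Theorem 4.4 can be read as a $C^*$-algebraic form of this splitting, made available by $\mathcal Z$-stability.

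We have not proved a classification theorem for the real forms of all simple nuclear $\mathcal Z$-stable algebras with the UCT. Corollary 6.3 turns a suitable real embedding into a real isomorphism. What is still missing in general is the construction of such an embedding from real $K$-theory and traces. Nor do we know whether a strongly self-absorbing algebra outside the UCT class, should one exist, must have a real form at all.

## References

[1] M. F. Atiyah, *K-theory and reality*, Quart. J. Math. Oxford **17** (1966).

[2] B. Blackadar, *Symmetries of the CAR algebra*, Ann. of Math. **131** (1990).

[3] J. L. Boersema, *Real $C^*$-algebras, united K-theory, and the Künneth formula*, K-Theory **26** (2002).

[4] J. L. Boersema, E. Ruiz and P. J. Stacey, *The classification of real purely infinite simple $C^*$-algebras*, Doc. Math. **16** (2011).

[5] J. Carrión, J. Gabe, C. Schafhauser, A. Tikuisis and S. White, *Classifying $*$-homomorphisms I: Unital simple nuclear $C^*$-algebras*, arXiv:2307.06480.

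[6] M.-D. Choi, *Almost commuting matrices need not be nearly commuting*, Proc. Amer. Math. Soc. **102** (1988).

[7] M. Dadarlat and U. Pennig, *A Dixmier–Douady theory for strongly self-absorbing $C^*$-algebras*, J. Reine Angew. Math. **718** (2016).

[8] M. Dadarlat and W. Winter, *On the KK-theory of strongly self-absorbing $C^*$-algebras*, Math. Scand. **104** (2009).

[9] R. Deeley, I. Putnam and K. Strung, *Constructing minimal homeomorphisms on point-like spaces and a dynamical presentation of the Jiang–Su algebra*, J. Reine Angew. Math. **742** (2018).

[10] E. Gardella, I. Hirshberg and L. Santiago, *Rokhlin dimension: duality, tracial properties, and crossed products*, Ergodic Theory Dynam. Systems **41** (2021).

[11] T. Giordano, *A classification of approximately finite real $C^*$-algebras*, J. Reine Angew. Math. **385** (1988).

[12] T. Giordano and V. Jones, *Antiautomorphismes involutifs du facteur hyperfini de type II$_1$*, C. R. Acad. Sci. Paris **290** (1980).

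[13] K. R. Goodearl and D. E. Handelman, *Classification of ring and $C^*$-algebra direct limits of finite-dimensional semisimple real algebras*, Mem. Amer. Math. Soc. **69** (1987).

[14] I. Hirshberg and N. C. Phillips, *Rokhlin dimension: obstructions and permanence properties*, Doc. Math. **20** (2015).

[15] I. Hirshberg, W. Winter and J. Zacharias, *Rokhlin dimension and $C^*$-dynamics*, Comm. Math. Phys. **335** (2015).

[16] M. Izumi, *Finite group actions on $C^*$-algebras with the Rohlin property, I*, Duke Math. J. **122** (2004).

[17] X. Jiang and H. Su, *On a simple unital projectionless $C^*$-algebra*, Amer. J. Math. **121** (1999).

[18] E. Kirchberg and M. Rørdam, *Central sequence $C^*$-algebras and tensorial absorption of the Jiang–Su algebra*, J. Reine Angew. Math. **695** (2014).

[19] E. Kirchberg and M. Rørdam, *When central sequence $C^*$-algebras have characters*, arXiv:1409.1395.

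[20] M. Rørdam, *Classification of nuclear, simple $C^*$-algebras*, Encyclopaedia Math. Sci. **126**, Springer, 2002.

[21] M. Rørdam, *The stable and the real rank of $\mathcal Z$-absorbing $C^*$-algebras*, Internat. J. Math. **15** (2004).

[22] M. Rørdam and W. Winter, *The Jiang–Su algebra revisited*, J. Reine Angew. Math. **642** (2010).

[23] Y. Sato, *The Rohlin property for automorphisms of the Jiang–Su algebra*, J. Funct. Anal. **259** (2010).

[24] P. J. Stacey, *Involutory $*$-antiautomorphisms in direct limits of matrix algebras*, J. London Math. Soc. **30** (1984).

[25] P. J. Stacey, *A real Jiang–Su algebra*.

[26] P. J. Stacey, *Real structure in unital separable simple $C^*$-algebras with tracial rank zero and with a unique tracial state*, New York J. Math. **12** (2006).

[27] E. Størmer, *Real structure in the hyperfinite factor*, Duke Math. J. **47** (1980).

[28] A. Toms and W. Winter, *Strongly self-absorbing $C^*$-algebras*, Trans. Amer. Math. Soc. **359** (2007).

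[29] W. Winter, *Strongly self-absorbing $C^*$-algebras are $\mathcal Z$-stable*, J. Noncommut. Geom. **5** (2011).

[30] OpenAI, *The Kirchberg–Rørdam character criterion*, preprint, 2026.
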